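\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.55cm]{geometry}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools,stmaryrd,hyperref}
\hypersetup{colorlinks=true}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\title[A short proof of the Brakke-BV structure of flat flows]{A short proof of the Brakke-BV structure of flat flows in all dimensions}
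\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Gennaro and Stuvard proved that, up to ambient dimension seven, the scheme of Almgren--Taylor--Wang and Luckhaus--Sturzenhecker subconverges to an integral Brakke flow whose mean curvature drives the limiting sets. We give a short proof of their theorem which works in every dimension. It rests on the coarea formula and the submodularity of the perimeter, and uses neither smoothness of the discrete minimizers nor a calibration.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Minimizing movements and their limits}
Smooth sets $E_t\subset\R^{n+1}$ move by mean curvature when the velocity of $\partial E_t$ is its mean curvature vector $\bH$. This motion is the steepest descent of the perimeter $P$ for the $L^2$ metric on normal velocities. In localized form, for every test function $\varphi=\varphi(x)$,
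\begin{equation}\label{intro:smooth}
 \frac{d}{dt}\int_{\partial E_t}\varphi\,d\HH^n
 =\int_{\partial E_t}\bigl(\nabla\varphi\cdot\bH-\varphi|\bH|^2\bigr)\,d\HH^n\,.
\end{equation}
To continue the motion past singularities one needs weak solutions. Brakke \cite{Bra} asks a family of varifolds to satisfy \eqref{intro:smooth} as an inequality, while the level-set theory \cite{CGG,ES} is built on the comparison principle.

Almgren--Taylor--Wang \cite{ATW} and Luckhaus--Sturzenhecker \cite{LS} turned the gradient structure into an approximation scheme. For a time step $h>0$, the successor of a set $F$ is any minimizer of
\begin{equation}\label{intro:scheme}
 \cJ(G):=P(G)+\frac1h\int_{G\triangle F}\dist(x,\partial F)\,dx\,.
\end{equation}
Iteration gives discrete flows $E^h_t$, whose $L^1$ limits as $h\to0$ are the \emph{flat flows}. Two sheets of $\partial E_t^h$ may merge and cancel in such a limit, and this makes it hard to find the equation solved by a flat flow.

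In \cite{LS} a distributional form of the motion law is derived under the hypothesis that no perimeter is lost, namely
\begin{equation}\label{intro:energy}
 \int_0^TP(E^h_t)\,dt\longrightarrow\int_0^TP(E_t)\,dt\,.
\end{equation}
De Philippis and Laux \cite{DL} verified \eqref{intro:energy} for mean-convex data. Under a similar hypothesis, Laux and Otto \cite{LO} proved Brakke's inequality for the thresholding scheme. Laux and Poiatti \cite{LP} avoid the hypothesis in $\R^2$ and $\R^3$ by changing the second term in \eqref{intro:scheme}, and obtain De Giorgi varifold solutions. If the level-set evolution of the initial datum does not fatten, Antonini, De Rosa, Morini and Stuvard \cite{ADMS} show by elliptic regularization that the flat flow is a unit-density Brakke flow, in any dimension and for a large class of anisotropies.

\subsection{The Brakke-BV theorem}
For the original scheme and general data, the problem was solved by De Gennaro and Stuvard \cite{DS} when $n\le6$. Their answer is phrased in terms of the \emph{generalized BV flows} of Stuvard and Tonegawa \cite{ST}, which are related to Ilmanen's enhanced motions \cite{Ilm}. The cancelled sheets are kept in a Brakke flow, and the mean curvature of that flow moves the sets. We give a simpler proof of their theorem, which also removes the restriction on $n$. Here $V_G$ is the unit-density varifold of the reduced boundary $\partial^*G$.

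\begin{theorem*}
Let $n\ge1$, let $E_0\subset\R^{n+1}$ be a bounded set of finite perimeter with $|\partial E_0|=0$, and let $E^h_t$ be discrete flows from $E_0$ converging to a flat flow $E_t$. Along a subsequence, $\|V_{E^h_t}\|\rightharpoonup\|V_t\|$ for every $t\ge0$ and $V_{E_t^h}\,dt\rightharpoonup V_t\,dt$, where $\{V_t\}_{t\ge0}$ is an integral Brakke flow such that
\begin{gather*}
 |D\chi_{E_0}|=\|V_0\|=\lim_{t\to0^+}\|V_t\|\,,\qquad
 |D\chi_{E_t}|\le\|V_t\|\quad\text{for every }t\,,\\
 \partial\llbracket E_t\rrbracket=[V_t]\quad\mathrm{mod}(2)\quad\text{for a.e. }t\,.
\end{gather*}
Moreover, if $\bH$ is the generalized mean curvature of this flow, then for all $0\le s<t$ and $\phi\in C^1_c(\R^{n+1}\times[0,\infty))$
\begin{equation}\label{intro:BV}
 \int_{E_t}\phi(x,t)\,dx-\int_{E_s}\phi(x,s)\,dx
 =\int_s^t\left(\int_{E_\tau}\partial_\tau\phi\,dx
 +\int_{\partial^*E_\tau}\phi\,\bH\cdot\nu_{E_\tau}\,d\HH^n\right)d\tau\,.
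\end{equation}
\end{theorem*}

This is the content of Theorems \ref{thm:brakke} and \ref{thm:BV}, which for $n\le6$ are Theorems 3.8 and 4.4 of \cite{DS}. No result of \cite{DS} enters the proof. Besides standard facts on $BV$ functions and on the minimizers of \eqref{intro:scheme}, we use only Allard's integral compactness theorem and White's mod$(2)$ supplement to it. Both are used in \cite{DS} as well.

\subsection{Strategy of the proof}
Let $E$ be the successor of $F$. From \cite{DS} we take the idea of arguing by duality: one compares $E$ with the image $G$ of $F$ under the flow, for time $h$, of a smooth field $b$, and optimizes in $b$ after letting $h\to0$. The difficulty is to insert the weight $\varphi$ in this comparison and to recognize the transport term $\nabla\varphi\cdot\bH$.

In \cite{DS} the weight is inserted by means of a calibration, which comes from the Rudin--Osher--Fatemi problem and is handled through Anzellotti's pairings. The resulting terms are computed in normal coordinates. This requires curvature and reach bounds at scale $\sqrt h$, proved by two blow-up arguments that use regularity theory and the stable Bernstein theorem; hence $n\le6$. We neither need nor recover those bounds. We use three elementary observations instead.

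\smallskip
\emph{A convex combination localizes minimality.} By the coarea formula, $\chi_E$ minimizes the convex extension of $\cJ$ to functions with values in $[0,1]$. This is well known and underlies Chambolle's algorithm \cite{Cha}. We test it with
\[
 (1-\lambda-\varphi)\chi_E+\varphi\chi_G+w\,,\qquad 0\le w\le\lambda\,.
\]
The choice $w=0$ already gives the $L^2$ bound on the discrete mean curvature, with the sharp constant. If $w$ is a steep ramp in the signed distance $d_F$, then expanding the total variation around $\nabla w$ produces the transport term. The only price is the energy of the parallel sets $\{d_F<\rho\}$. The same energy serves in \cite[Lemma 3.5]{DS} to compare the calibration with $\nabla d_F$, and our ramp can be seen as a primal form of that estimate. A localized minimality property is also the starting point of \cite{LO}.

\smallskip
\emph{Parallel sets are unions of translates.} Each translate of $F$ is an almost minimizer of the perimeter. Adding the translates one at a time and using submodularity, we bound the perimeter of $\{d_F<\rho\}$ by $P(F)+C|\rho|/\sqrt h$. Submodularity and translations are familiar tools for outward minimizing sets; see \cite{DL,CN}.

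\smallskip
\emph{It suffices to deform where the weight is constant.} We only use fields $b$ supported in $\{\varphi=1\}$, so that $b$ and $\nabla\varphi$ never interact. Nothing is lost. Indeed, for the limit measure $\mu=\|V_t\|\,dt$, the case $b=0$ shows that $-\partial_t\mu-\diver(\bH\mu)$ is a nonnegative measure, and a lower bound for a measure can be checked on open sets.

\smallskip
Finally, \eqref{intro:BV} expresses that $(\bH,1)$ is tangent to the space-time boundary of the flat flow. This principle is due to Mugnai and R\"oger \cite[Proposition 3.3]{MR}, and was developed in \cite{ST,Tas} into the criterion quoted in \cite{DS}. We prove the version we need in a few lines.

\smallskip
Section \ref{sec:prelim} contains the estimates for a single step of the scheme. Brakke's inequality is proved in Section \ref{sec:Brakke}, and the identity \eqref{intro:BV} in Section \ref{sec:BV}.

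\section{Preliminary estimates}\label{sec:prelim}

\subsection{The scheme and its standard properties}
From now on $n\ge1$ is arbitrary. We refer to \cite{AFP,Mag} for $BV$ functions and sets of finite perimeter. We write $|G|$ for Lebesgue measure, $\nu_G$ for the outer normal, and $\mu(\psi)$ for $\int\psi\,d\mu$. A varifold $V$ has weight measure $\|V\|$ and first variation $\delta V(X)=\int\diver_SX(x)\,dV(x,S)$. It has generalized mean curvature $\bH$ if $\delta V(X)=-\int\bH\cdot X\,d\|V\|$ for all $X\in C^1_c$.

For a nonempty bounded set $F$, let $d_F:=\dist(\cdot,F)-\dist(\cdot,\R^{n+1}\setminus F)$. This function is $1$-Lipschitz, $|d_F|=\dist(\cdot,\partial F)$, and $|\nabla d_F|=1$ a.e.\ outside $\partial F$. A \emph{weight} is a nonnegative locally Lipschitz function $\varphi$ on $\R^{n+1}$. We set
\[
 P_\varphi(G):=\int_{\partial^*G}\varphi\,d\HH^n\,,\qquad
 D_\varphi(G,F):=\int_{G\triangle F}\varphi|d_F|\,dx=\int(\chi_G-\chi_F)\,\varphi\,d_F\,dx\,,
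\]
and drop the subscript when $\varphi\equiv1$. The functional $P_\varphi$ is lower semicontinuous in $L^1_{\rm loc}$ and submodular:
\begin{equation}\label{eq:submod}
 P_\varphi(G\cup G')+P_\varphi(G\cap G')\le P_\varphi(G)+P_\varphi(G')\,.
\end{equation}
Both facts follow by applying \cite[Proposition 12.15, Lemma 12.22]{Mag} in the open sets $\{\varphi>\theta\}$ and integrating in $\theta>0$.

Fix a bounded set $E_0$ of finite perimeter with $|\partial E_0|=0$, and let $M:=P(E_0)$.

\begin{definition}[Discrete flow]
Let $h>0$ and $E^h_0:=E_0$. For $k\ge1$, let $E^h_k$ be any minimizer of $G\mapsto P(G)+\frac1hD(G,E^h_{k-1})$ among sets of finite perimeter, with $E^h_k:=\emptyset$ if $E^h_{k-1}=\emptyset$. The discrete flow is $E^h_t:=E^h_{[t/h]}$ for $t\ge0$, where $[\cdot]$ is the integer part.
\end{definition}

Minimizers exist \cite{ATW,LS}. They stay in any ball containing $E_0$, because intersecting with the ball lowers both terms of the energy. A minimizer $E$ is an almost minimizer of the perimeter, so at each $x\in\spt|D\chi_E|$ the ratio $|E\cap B_r(x)|/|B_r(x)|$ stays away from $0$ and $1$ as $r\to0$ \cite[Theorem 21.11]{Mag}. Hence $\spt|D\chi_E|$ is Lebesgue negligible. As usual, for $k\ge1$ the set $E=E^h_k$ is identified with its representative $\{x:|B_r(x)\setminus E|=0\text{ for some }r>0\}$. Thus
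\begin{equation}\label{eq:repr}
 E\text{ is open}\,,\qquad \partial E=\partial(\R^{n+1}\setminus\overline E)=\spt|D\chi_E|\,,\qquad|\partial E|=0\,.
\end{equation}
For $n\le6$ this is the representative chosen in \cite{DS}. We need no regularity beyond \eqref{eq:repr}.

When we discuss the $k$-th step we assume $E^h_{k-1}\ne\emptyset$, since later steps contribute nothing to the sums below, and we abbreviate
\begin{gather*}
 E:=E^h_k\,,\qquad F:=E^h_{k-1}\,,\qquad d:=d_F\,,\qquad \omega_k:=P(F)-P(E)\,,\\
 \cJ_\varphi(G):=P_\varphi(G)+\tfrac1hD_\varphi(G,F)\,,\qquad \cJ:=\cJ_1\,.
\end{gather*}
We put $c:=1/(2n+6)$ and always take $h$ so small that $h\le h^{7/8}\le c\sqrt h$. The next lemma is classical \cite{ATW,LS}; we include its short proof.

\begin{lemma}[Standard estimates]\label{lem:standard}
For every $k\ge1$,
\begin{equation}\label{eq:energy}
 D(E,F)\le h\,\omega_k\,,\qquad P(E)\le M\,,\qquad \sum_{j\ge1}\omega_j\le M\,.
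\end{equation}
The varifold $V_E$ has generalized mean curvature
\begin{equation}\label{eq:EL}
 \bH_E=\frac dh\,\nu_E\,,
\end{equation}
and
\begin{equation}\label{eq:Linfty}
 |d|\le(n+2)\sqrt h\qquad\text{on }\partial E\cup(E\triangle F)\,.
\end{equation}
In particular, $|E^h_1\triangle E_0|\to0$ as $h\to0$.
\end{lemma}

\begin{proof}
The inequality $\cJ(E)\le\cJ(F)$ gives \eqref{eq:energy}, and \eqref{eq:EL} is the vanishing of the first variation of $\cJ$ \cite[Theorem 17.5, Proposition 17.8]{Mag}.

Let $B=B_{\sqrt h}(x)$. The divergence theorem for the field $y\mapsto(y-x)/\sqrt h$ gives $P(A)\ge(n+1)|A|/\sqrt h$ for $A\subset B$, with equality for $A=B$. By minimality and \eqref{eq:submod},
\[
 0\le\cJ(E\cup B)-\cJ(E)\le P(B)-P(E\cap B)+\frac1h\int_{B\setminus E}d\,dy
 \le\int_{B\setminus E}\Bigl(\frac{n+1}{\sqrt h}+\frac dh\Bigr)dy\,.
\]
If $d(x)<-(n+2)\sqrt h$, the last integrand is negative, so $B\subset E$. If $d(x)>(n+2)\sqrt h$, the same argument for the complement, with competitor $E\setminus B$, gives $B\cap E=\emptyset$. This proves \eqref{eq:Linfty}. The last assertion follows because $\partial E_0$ is compact and negligible.
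\end{proof}

\subsection{Localized minimality via relaxation}

\begin{lemma}[Localized comparison]\label{lem:local}
Let $k\ge1$, let $\varphi$ be a weight, and let $G$ be a bounded set of finite perimeter. Let $w\ge0$ be Lipschitz with compact support, and set $\lambda:=\max w$. Then
\begin{equation}\label{eq:local}
 \cJ_\varphi(E)-\cJ_\varphi(G)
 \le\int\Bigl(\bigl|\nabla w+(\chi_G-\chi_E)\nabla\varphi\bigr|-|\nabla w|\Bigr)dx
 +\int_0^\lambda\bigl(\cJ(\{w>\theta\})-\cJ(E)\bigr)\,d\theta\,.
\end{equation}
In particular, for $w=0$,
\begin{equation}\label{eq:crude}
 \cJ_\varphi(E)\le\cJ_\varphi(G)+\int_{E\triangle G}|\nabla\varphi|\,dx\,.
\end{equation}
\end{lemma}

\begin{proof}
Only the values of $\varphi$ on a large ball matter, so we may assume that $\varphi$ is bounded. Both sides of \eqref{eq:local} are positively $1$-homogeneous in $(\varphi,w)$, so we may also assume $\varphi+\lambda\le1$. Then
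\[
 v:=(1-\lambda-\varphi)\chi_E+\varphi\chi_G+w
\]
is a compactly supported $BV$ function with values in $[0,1]$. By the minimality of $E$ and the coarea formula \cite[Theorem 3.40]{AFP},
\[
 \cJ(E)\le\int_0^1\cJ(\{v>\theta\})\,d\theta=|Dv|(\R^{n+1})+\frac1h\int(v-\chi_F)\,d\,dx\,.
\]
We insert the identities
\begin{align*}
 Dv&=(1-\lambda-\varphi)D\chi_E+\varphi\,D\chi_G+\bigl(\nabla w+(\chi_G-\chi_E)\nabla\varphi\bigr)\,dx\,,\\
 v-\chi_F&=(1-\lambda-\varphi)(\chi_E-\chi_F)+\varphi(\chi_G-\chi_F)+(w-\lambda\chi_F)\,,
\end{align*}
and use the triangle inequality for $|Dv|$. This gives
\[
 \lambda\cJ(E)+\cJ_\varphi(E)-\cJ_\varphi(G)
 \le\int\bigl|\nabla w+(\chi_G-\chi_E)\nabla\varphi\bigr|\,dx+\frac1h\int(w-\lambda\chi_F)\,d\,dx\,.
\]
By the coarea formula again, the last term equals $\int_0^\lambda\cJ(\{w>\theta\})\,d\theta-\int|\nabla w|\,dx$.
\end{proof}

The first application supplies one half of the term $\varphi|\bH|^2$ in Brakke's inequality.

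\begin{corollary}[Sharp $L^2$ curvature bound]
For $k\ge1$ and every Lipschitz weight $\varphi$,
\begin{equation}\label{eq:curv}
 \frac h2\int_{\partial^*E}\varphi|\bH_E|^2\,d\HH^n
 \le\frac1hD_\varphi(E,F)+(n+2)\|\nabla\varphi\|_\infty\sqrt h\,\omega_k\,.
\end{equation}
\end{corollary}

\begin{proof}
Apply \eqref{eq:crude} with $G=F$ and the weight $\varphi d^2$, which vanishes on $\partial F$:
\[
 \int_{\partial^*E}\varphi d^2\,d\HH^n\le\int_{E\triangle F}\bigl(2\varphi|d|+d^2|\nabla\varphi|\bigr)\,dx\,.
\]
Divide by $2h$ and use \eqref{eq:energy}--\eqref{eq:Linfty}.
\end{proof}

\subsection{Parallel sets via submodularity}
For $k\ge2$ the set $F$ is itself a minimizer. This controls its parallel sets $F_\rho:=\{d<\rho\}$.

\begin{lemma}[Parallel sets]\label{lem:parallel}
Let $k\ge2$, let $\psi$ be a bounded Lipschitz weight, and set $\Lambda_\psi:=(n+3)\|\psi\|_\infty/\sqrt h+\|\nabla\psi\|_\infty$. For $|\rho|\le c\sqrt h$,
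\begin{equation}\label{eq:parallel}
 |F_\rho\triangle F|\le2M|\rho|\,,\qquad P_\psi(F_\rho)\le P_\psi(F)+2M\Lambda_\psi|\rho|\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Linfty} at step $k-1$, we have $|d_{E^h_{k-2}}|\le(n+3)\sqrt h$ within distance $\sqrt h$ of $\partial F$. Hence \eqref{eq:crude} at step $k-1$ gives
\begin{equation}\label{eq:almostmin}
 P_\psi(F)\le P_\psi(G)+\Lambda_\psi|F\triangle G|
 \qquad\text{if }F\triangle G\subset\{\dist(\cdot,\partial F)\le\sqrt h\}\,.
\end{equation}
Translating $\psi$ does not change $\Lambda_\psi$, so \eqref{eq:almostmin} also holds for every translate of $F$.

Let $0<\rho\le c\sqrt h$ and let $(y_j)_{j\ge1}$ be dense in $B_\rho(0)$. Put $F^j:=F+y_j$, $U_0:=F$ and $U_j:=U_{j-1}\cup F^j$. Since $F$ is open, $U_j$ increases to $F+B_\rho(0)=F_\rho$. If $x\in F^j\setminus U_{j-1}$, then $x\notin F$, that is, $x+y_j\notin F^j$; hence $\dist(x,\partial F^j)\le\rho$. We may therefore compare $F^j$ with $F^j\cap U_{j-1}$ in \eqref{eq:almostmin}. Together with \eqref{eq:submod}, this yields
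\[
 P_\psi(U_j)-P_\psi(U_{j-1})\le P_\psi(F^j)-P_\psi(F^j\cap U_{j-1})\le\Lambda_\psi|U_j\setminus U_{j-1}|\,.
\]
Summing over $j$ and using lower semicontinuity, we find
\begin{equation}\label{eq:growth}
 P_\psi(F_\rho)\le P_\psi(F)+\Lambda_\psi|F_\rho\triangle F|\,.
\end{equation}
By \eqref{eq:repr}, the open set $\R^{n+1}\setminus\overline F$ also satisfies \eqref{eq:almostmin}, and its signed distance is $-d$. The level sets of $d$ are negligible, because $|\nabla d|=1$ a.e. So the same argument proves \eqref{eq:growth} for $-c\sqrt h\le\rho<0$.

Finally, the coarea formula and \eqref{eq:growth} with $\psi\equiv1$ give
\[
 |F_\rho\triangle F|=\Bigl|\int_0^\rho P(F_\sigma)\,d\sigma\Bigr|\le|\rho|\bigl(M+\Lambda_1|F_\rho\triangle F|\bigr)\,.
\]
As $|\rho|\Lambda_1\le\frac12$, this is the first inequality in \eqref{eq:parallel}. The second then follows from \eqref{eq:growth}.
\end{proof}

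\begin{corollary}[Swept volume]
For $k\ge2$, $0<r\le c\sqrt h$ and every Lipschitz weight $\psi\le1$,
\begin{equation}\label{eq:swept}
 \int_{E\triangle F}\psi\,dx\le2r\bigl(P_\psi(F)+2M\Lambda_\psi r\bigr)+\frac hr\,\omega_k\,.
\end{equation}
In particular,
\begin{equation}\label{eq:volume}
 |E\triangle F|\le4Mr+\frac hr\,\omega_k\,,\qquad\text{and so}\qquad|E\triangle F|\le4Mh+\omega_k\,.
\end{equation}
\end{corollary}

\begin{proof}
The integral of $\psi$ over $\{|d|<r\}$ is $\int_{-r}^rP_\psi(F_\rho)\,d\rho$, to which \eqref{eq:parallel} applies. The rest of $E\triangle F$ has measure at most $D(E,F)/r\le h\omega_k/r$. For \eqref{eq:volume} take $\psi\equiv1$, and then $r=h$.
\end{proof}

Summing \eqref{eq:volume} with $r=ch/\sqrt{t-s+h}$ over the steps between times $s<t$, we recover the usual estimate
\[
 |E^h_t\triangle E^h_s|\le C_nM\sqrt{t-s+h}+|E^h_1\triangle E_0|\,.
\]
With the perimeter bound, it shows that every sequence $h\to0$ has a subsequence as in the next definition.

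\begin{definition}[Flat flow]
A family $\{E_t\}_{t\ge0}$ is a flat flow from $E_0$ if, along some sequence $h\to0$, there are discrete flows with $|E^h_t\triangle E_t|\to0$ for every $t\ge0$.
\end{definition}

By the same estimate the convergence is locally uniform in $t$, and
\begin{equation}\label{eq:holder}
 |E_t\triangle E_s|\le C_nM\sqrt{t-s}\qquad\text{for }0\le s<t\,.
\end{equation}

\section{Brakke's inequality}\label{sec:Brakke}

In this section $C$ denotes constants depending only on $n$, $M$ and upper bounds for the $C^2$ norms of the test functions $\varphi$ and $b$.

\subsection{The transport term}
A suitable choice of $w$ turns the unsigned error in \eqref{eq:crude} into $-h\,\delta V_E(\nabla\varphi)=h\int_{\partial^*E}\nabla\varphi\cdot\bH_E\,d\HH^n$.

\begin{lemma}[Transport term]\label{lem:transport}
Let $k\ge2$ and $0\le\varphi\in C^\infty_c(\R^{n+1})$. If $G$ is a bounded set of finite perimeter and $\nabla\varphi=0$ on $G\triangle F$, then
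\[
 \cJ_\varphi(E)\le\cJ_\varphi(G)-h\,\delta V_E(\nabla\varphi)+Ch^{1/8}(h+\omega_k)\,.
\]
\end{lemma}

\begin{proof}
Set $r:=h^{7/8}$ and $K:=h^{-1/8}$. We apply Lemma \ref{lem:local} with the ramp
\[
 w:=K\min\{2r,(r-d)_+\}\,,\qquad \nabla w=-K\chi_{\{|d|<r\}}\nabla d\,.
\]
For $0<\theta<\lambda\le2Kr$ we have $\{w>\theta\}=F_\rho$ with $\rho=r-\theta/K\in(-r,r)$. By \eqref{eq:parallel},
\[
 \cJ(F_\rho)-\cJ(E)\le P(F_\rho)+\frac rh|F_\rho\triangle F|-P(E)\le\omega_k+\frac{Cr}{\sqrt h}\,.
\]
So the second integral in \eqref{eq:local} is at most $2Kr(\omega_k+Cr/\sqrt h)\le2h^{3/4}\omega_k+Ch^{9/8}$.

For the first integral, let $\xi:=(\chi_E-\chi_F)\nabla\varphi$. By assumption $\xi=(\chi_E-\chi_G)\nabla\varphi$. On $\{|d|<r\}$ the integrand is, almost everywhere,
\[
 |K\nabla d+\xi|-K=\sqrt{K^2+2K\,\xi\cdot\nabla d+|\xi|^2}-K\le\xi\cdot\nabla d+\frac{|\xi|^2}{2K}\,.
\]
On $\{|d|\ge r\}$ it is $|\xi|\le\xi\cdot\nabla d+2|\xi||d|/r$. Since $|\xi|\le C\chi_{E\triangle F}$, the estimates \eqref{eq:volume} and \eqref{eq:energy} bound the first integral by
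\[
 \int\xi\cdot\nabla d\,dx+\frac CK|E\triangle F|+\frac CrD(E,F)
 \le\int\xi\cdot\nabla d\,dx+Ch^{1/8}(h+\omega_k)\,.
\]
It remains to apply the divergence theorem on $E$ and on $F$ to the Lipschitz field $d\,\nabla\varphi$, which vanishes on $\partial F$. By \eqref{eq:EL} and \eqref{eq:energy},
\[
 \int\xi\cdot\nabla d\,dx
 =\int_{\partial^*E}d\,\nabla\varphi\cdot\nu_E\,d\HH^n-\int(\chi_E-\chi_F)\,d\,\Delta\varphi\,dx
 \le-h\,\delta V_E(\nabla\varphi)+Ch\,\omega_k\,.\qedhere
\]
\end{proof}

\subsection{The discrete inequality}
For a varifold $V$ and a vector field $b$, set
\[
 Q(V,b):=\delta V(b)+\frac12\int|b|^2\,d\|V\|\,.
\]
This quantity is continuous under varifold convergence. The next statement takes the place of \cite[Proposition 3.7]{DS}.

\begin{proposition}[Discrete Brakke inequality]\label{prop:discrete}
Let $k\ge2$, $\varphi\in C^\infty_c(\R^{n+1};[0,1])$ and $b\in C^\infty_c(\R^{n+1};\R^{n+1})$, with $\varphi=1$ on $\spt b$. Then
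\begin{equation}\label{eq:discrete}
 P_\varphi(E)-P_\varphi(F)\le h\bigl[Q(V_E,b)+Q(V_F,b)-\delta V_E(\nabla\varphi)\bigr]+Ch^{1/8}(h+\omega_k)\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi_\sigma$ be the flow of $b$, and set $G_\sigma:=\Phi_\sigma(F)$ and $G:=G_h$. The tangential Jacobian of $\Phi_\sigma$ on a plane $S$ is $1+\sigma\diver_Sb+O(\sigma^2)$, so
\[
 P(G)\le P(F)+h\,\delta V_F(b)+Ch^2\,.
\]
For $p\in\partial^*F$ we have $|d(\Phi_\sigma(p))|\le|\Phi_\sigma(p)-p|\le\sigma|b(p)|+C\sigma^2$ and $|b(\Phi_\sigma(p))|\le|b(p)|+C\sigma$. Differentiating $\sigma\mapsto\int_{G_\sigma}d\,dx$ and using the area formula, we get
\[
 D(G,F)=\int_0^h\int_{\partial^*G_\sigma}d\;b\cdot\nu_{G_\sigma}\,d\HH^n\,d\sigma
 \le\frac{h^2}2\int_{\partial^*F}|b|^2\,d\HH^n+Ch^3\,.
\]
The sets $G$ and $F$ agree outside $\spt b$, while $\varphi=1$ and $\nabla\varphi=0$ on $\spt b$. Therefore
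\[
 \cJ_\varphi(G)-P_\varphi(F)=\cJ(G)-P(F)\le h\,Q(V_F,b)+Ch^2\,,
\]
and Lemma \ref{lem:transport} applies. It gives
\[
 P_\varphi(E)-P_\varphi(F)\le-\frac1hD_\varphi(E,F)+h\bigl[Q(V_F,b)-\delta V_E(\nabla\varphi)\bigr]+Ch^{1/8}(h+\omega_k)\,.
\]
Since $\varphi=1$ on $\spt b$, we have $-\frac12\varphi|\bH_E|^2\le\frac12|b|^2-\bH_E\cdot b$. Thus \eqref{eq:curv} yields $-\frac1hD_\varphi(E,F)\le h\,Q(V_E,b)+C\sqrt h\,\omega_k$, and \eqref{eq:discrete} follows.
\end{proof}

\subsection{Brakke's inequality by localization}
We use the same notion of Brakke flow as \cite{DS}. For a function $f$ that depends on time, $f_t$ denotes its restriction to time $t$.

\begin{definition}[Integral Brakke flow]
A measurable family $\{V_t\}_{t\ge0}$ of $n$-varifolds, with locally uniformly bounded masses, is an integral Brakke flow if the following holds. For a.e.\ $t$ the varifold $V_t$ is integral and has generalized mean curvature $\bH(\cdot,t)$; the field $\bH$ is square integrable for $\|V_t\|\,dt$ on bounded time intervals; and
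\begin{equation}\label{eq:Brakke}
 \|V_t\|(\varphi_t)-\|V_s\|(\varphi_s)
 \le\int_s^t\int\bigl(\partial_\tau\varphi+\nabla\varphi\cdot\bH-\varphi|\bH|^2\bigr)\,d\|V_\tau\|\,d\tau
\end{equation}
for all $0\le s<t$ and all $0\le\varphi\in C^1_c(\R^{n+1}\times[0,\infty))$.
\end{definition}

We need the following special case of the theorems of Allard \cite[Theorem 6.4]{All} and White \cite[Theorem 1.2]{Whi}.

\begin{theorem}[Allard, White]\label{thm:AW}
Let $G_j$ be sets of finite perimeter in a fixed ball, with $|G_j\triangle G|\to0$ and
\[
 \sup_j\bigl(P(G_j)+\|\delta V_{G_j}\|(\R^{n+1})\bigr)<\infty\,.
\]
Then a subsequence of $V_{G_j}$ converges to an integral varifold $V$, and $V=V_G+2Z$ for some integral varifold $Z$. Equivalently, the mod$(2)$ chain $[V]$ associated with $V$ is $\partial\llbracket G\rrbracket$.
\end{theorem}

\begin{theorem}\label{thm:brakke}
Let $n\ge1$, let $E_0\subset\R^{n+1}$ be a bounded set of finite perimeter with $|\partial E_0|=0$, and let $E^h_t$ converge to a flat flow $E_t$ along a sequence $h\to0$. There is a subsequence along which $\|V_{E^h_t}\|$ converges weakly for every $t\ge0$. For any such subsequence there is an integral Brakke flow $\{V_t\}_{t\ge0}$ with $V_0=V_{E_0}$ and
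\[
 \|V_{E^h_t}\|\rightharpoonup\|V_t\|\quad\text{for every }t\ge0\,,\qquad V_{E^h_t}\,dt\rightharpoonup V_t\,dt\,.
\]
It has the following properties.
\begin{itemize}
\item[(i)] As $t\to0^+$, we have $\|V_t\|\rightharpoonup|D\chi_{E_0}|$, both $P(E_t)$ and $\|V_t\|(\R^{n+1})$ tend to $P(E_0)$, and $\|V_t\|-|D\chi_{E_t}|\to0$ in total variation.
\item[(ii)] $|D\chi_{E_t}|\le\|V_t\|$ for every $t\ge0$.
\item[(iii)] $[V_t]=\partial\llbracket E_t\rrbracket$ $\mathrm{mod}(2)$ for a.e.\ $t>0$.
\item[(iv)] $\|V_t\|(\R^{n+1})+\int_0^t\int|\bH|^2\,d\|V_\tau\|\,d\tau\le P(E_0)$ for every $t\ge0$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $V^h_t:=V_{E^h_t}$ and $\mu^h_t:=\|V^h_t\|$. These measures have mass at most $M$ and are supported in a fixed ball. Steps 1, 2 and 4 follow the usual pattern for limits of curvature flows; compare \cite[\S7]{Ilm} and \cite{DS}.

\smallskip
\noindent\textbf{Step 1:} \textit{Convergence of the weight measures.}
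Let $0\le\psi\in C^1_c(\R^{n+1})$. By \eqref{eq:crude} with $G=F$,
\begin{equation}\label{eq:increment}
 P_\psi(E^h_k)-P_\psi(E^h_{k-1})\le\|\nabla\psi\|_\infty|E^h_k\triangle E^h_{k-1}|\qquad\text{for }k\ge1\,.
\end{equation}
By \eqref{eq:volume} and Lemma \ref{lem:standard}, the sum of the right-hand sides over $k\le T/h$ is bounded independently of $h$. The functions $t\mapsto\mu^h_t(\psi)$ are uniformly bounded, so they are bounded in $BV(0,T)$ for every $T$. We apply Helly's theorem to a countable dense family of such $\psi$ and take a diagonal subsequence. Along it, $\mu^h_t\rightharpoonup\mu_t$ for every $t\ge0$, for some Radon measures $\mu_t$. From now on we work along any subsequence with this property, and set $\mu:=\mu_t\,dt$.

\smallskip
\noindent\textbf{Step 2:} \textit{The limit varifolds.}
Let $e_h(t):=\int|\bH_{E^h_t}|^2\,d\mu^h_t$ for $t\ge h$, and $e_h(t):=0$ for $t<h$. By \eqref{eq:curv} with $\varphi\equiv1$ and \eqref{eq:energy},
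\begin{equation}\label{eq:L2}
 \int_0^\infty e_h(t)\,dt\le2M\,.
\end{equation}
By Fatou's lemma, $e(t):=\liminf_he_h(t)$ is finite for a.e.\ $t>0$. Fix such a $t$. For $h\le t$ we have $\|\delta V^h_t\|(\R^{n+1})\le\sqrt{Me_h(t)}$, so Theorem \ref{thm:AW} applies to every subsequence along which $e_h(t)$ is bounded. Each of the resulting limits is integral with weight measure $\mu_t$, and an integral varifold is determined by its weight measure. Hence there is a single integral varifold $V_t$, with $\|V_t\|=\mu_t$ and satisfying (iii), such that
\begin{equation}\label{eq:bounded-sub}
 V^h_t\rightharpoonup V_t\quad\text{along every subsequence on which $e_h(t)$ is bounded.}
\end{equation}
Set $V_0:=V_{E_0}$. At the remaining times, which form a null set, let $V_t:=\mu_t\otimes\delta_S$ for a fixed plane $S$.

Let $f=f(x,S,t)$ be continuous with compact support. For a.e.\ $t$, \eqref{eq:bounded-sub} gives
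\[
 V_t(f_t)=\liminf_h\bigl(V^h_t(f_t)+e_h(t)\bigr)-e(t)\,,
\]
so $V_t$ is measurable in $t$. For each $\varepsilon>0$ it also gives $\bigl(|V^h_t(f_t)-V_t(f_t)|-\varepsilon e_h(t)\bigr)_+\to0$ for a.e.\ $t$. By dominated convergence and \eqref{eq:L2}, $\limsup_h\int_0^\infty|V^h_t(f_t)-V_t(f_t)|\,dt\le2M\varepsilon$. Therefore
\begin{equation}\label{eq:spacetime}
 \int_0^\infty|V^h_t(f_t)-V_t(f_t)|\,dt\longrightarrow0\,.
\end{equation}

Now \eqref{eq:L2}, \eqref{eq:spacetime} and the Cauchy--Schwarz inequality imply
\[
 \Bigl|\int_0^\infty\delta V_t(X_t)\,dt\Bigr|\le\sqrt{2M}\,\|X\|_{L^2(\mu)}
 \qquad\text{for }X\in C^1_c(\R^{n+1}\times(0,\infty);\R^{n+1})\,.
\]
So there is $\bH\in L^2(\mu;\R^{n+1})$ with $\int\delta V_t(X_t)\,dt=-\int\bH\cdot X\,d\mu$. Testing with products $\eta(t)Y(x)$, for $Y$ in a countable dense subset of $C^1_c$, shows that $\bH(\cdot,t)$ is the generalized mean curvature of $V_t$ for a.e.\ $t$.

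\smallskip
\noindent\textbf{Step 3:} \textit{Brakke's inequality.}
Fix $0\le s<t$. For $\varphi\in C^\infty_c(\R^{n+1}\times\R)$ define
\[
 \alpha(\varphi):=\mu_s(\varphi_s)-\mu_t(\varphi_t)+\int_s^t\int\bigl(\partial_\tau\varphi+\nabla\varphi\cdot\bH\bigr)\,d\mu_\tau\,d\tau\,.
\]
Suppose that $0\le\varphi\le1$, that $b\in C^\infty_c(\R^{n+1}\times\R;\R^{n+1})$, and that $\varphi=1$ on $\spt b$. For $[s/h]<k\le[t/h]$ we write
\[
 P_{\varphi_{kh}}(E^h_k)-P_{\varphi_{(k-1)h}}(E^h_{k-1})
 =\bigl[P_{\varphi_{kh}}(E^h_k)-P_{\varphi_{kh}}(E^h_{k-1})\bigr]+\int_{(k-1)h}^{kh}\mu^h_\tau(\partial_\tau\varphi)\,d\tau\,.
\]
We estimate the bracket by \eqref{eq:discrete} with tests $\varphi_{kh},b_{kh}$ if $k\ge2$, and by \eqref{eq:increment} if $k=1$. Then we sum over $k$ and use $\sum_k\omega_k\le M$. The tests are smooth and the masses are bounded, so shifting the time arguments of the tests, or the limits of integration, by $O(h)$ changes the sum by $O(h)$. We obtain
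\begin{multline*}
 \mu^h_t(\varphi_t)-\mu^h_s(\varphi_s)
 \le\int_s^t\bigl[\mu^h_\tau(\partial_\tau\varphi)+2Q(V^h_\tau,b_\tau)-\delta V^h_\tau(\nabla\varphi_\tau)\bigr]\,d\tau\\
 +C(1+t)h^{1/8}+C|E^h_1\triangle E_0|\,.
\end{multline*}
By Step 1 and \eqref{eq:spacetime}, in the limit $h\to0$ this becomes
\begin{equation}\label{eq:dual}
 \alpha(\varphi)\ge\int_s^t\int\bigl(2\bH\cdot b-|b|^2\bigr)\,d\mu_\tau\,d\tau\,.
\end{equation}

The choice $b=0$ shows that the distribution $\alpha$ is nonnegative, hence a Radon measure. Let $U\subset\R^{n+1}\times\R$ be open. Given $b\in C^\infty_c(U;\R^{n+1})$, choose $\varphi\in C^\infty_c(U;[0,1])$ equal to $1$ on $\spt b$. Then $\alpha(U)\ge\alpha(\varphi)$, and \eqref{eq:dual} applies. Letting $b\to\chi_U\bH$ in $L^2(\mu)$, we get
\[
 \alpha(U)\ge\int_{U\cap\{s<\tau<t\}}|\bH|^2\,d\mu\,.
\]
By outer regularity, $\alpha\ge\chi_{\{s<\tau<t\}}|\bH|^2\mu$ as measures. This is \eqref{eq:Brakke} for smooth $\varphi\ge0$, and mollification extends it to $C^1$ tests.

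\smallskip
\noindent\textbf{Step 4:} \textit{The remaining properties.}
Property (iv) is \eqref{eq:Brakke} for a test equal to $1$ on a large ball, and (ii) is the lower semicontinuity of $P_\psi$. For a weight $\psi\le1$, \eqref{eq:holder} and (ii) give
\[
 P_\psi(E_0)\le\liminf_{t\to0^+}P_\psi(E_t)\le\liminf_{t\to0^+}\mu_t(\psi)\,.
\]
The same holds for $1-\psi$. Since $\mu_t(\R^{n+1})\le P(E_0)$, it follows that $\limsup_{t\to0^+}\mu_t(\psi)\le P_\psi(E_0)$. So both $P_\psi(E_t)$ and $\mu_t(\psi)$ tend to $P_\psi(E_0)$. In particular, the mass of the nonnegative measure $\mu_t-|D\chi_{E_t}|$ tends to zero. This proves (i).
\end{proof}

\section{The generalized BV identity and consequences}\label{sec:BV}

\begin{definition}[Generalized BV flow, \cite{ST}]
A pair $(\{V_t\},\{E_t\})$, formed by an integral Brakke flow and a family of sets of finite perimeter, is a generalized BV flow if $|D\chi_{E_t}|\le\|V_t\|$ for every $t$ and \eqref{intro:BV} holds for all $0\le s<t$ and $\phi\in C^1_c(\R^{n+1}\times[0,\infty))$.
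\end{definition}

The next lemma is a form of the tangency principle of \cite[Proposition 3.3]{MR} which does not ask for tangent planes of $\mu$. It replaces the criterion of \cite[Theorem 1.2]{Tas}.

\begin{lemma}[Tangency]\label{lem:tangent}
Let $\mu$ be a Radon measure on an open set $\Omega\subset\R^m$. Let $W\in L^1(\mu;\R^m)$ satisfy, for some constant $C_0$,
\begin{equation}\label{eq:divmeasure}
 \Bigl|\int W\cdot\nabla\phi\,d\mu\Bigr|\le C_0\|\phi\|_\infty\qquad\text{for all }\phi\in C^1_c(\Omega)\,.
\end{equation}
If $\cE$ has finite perimeter in $\Omega$ and $|D\chi_\cE|\ll\mu$, then $W\cdot\nu_\cE=0$ holds $|D\chi_\cE|$-a.e.\ in $\Omega$.
\end{lemma}

\begin{proof}
Let $U\subset\Omega$ be open, $f\in C^1(U)$ and $\psi\in C^1_c(U)$. As $\varepsilon\to0$, the functions $\phi_\varepsilon:=\varepsilon\psi\arctan(f/\varepsilon)$ tend to zero uniformly, while $\nabla\phi_\varepsilon\to\psi\chi_{\{f=0\}}\nabla f$ pointwise and boundedly. By \eqref{eq:divmeasure}, $\int_{\{f=0\}}\psi\,W\cdot\nabla f\,d\mu=0$. As $\psi$ is arbitrary, $W\cdot\nabla f=0$ at $\mu$-a.e.\ point of $\{f=0\}$. Thus $W$ is tangent to any given $C^1$ hypersurface at $\mu$-a.e.\ point of it.

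By De Giorgi's structure theorem \cite[Theorem 15.9]{Mag}, $|D\chi_\cE|$ is concentrated on countably many compact subsets of $C^1$ hypersurfaces, on each of which $\nu_\cE$ is normal to the hypersurface. Since $|D\chi_\cE|\ll\mu$, the claim follows.
\end{proof}

\begin{theorem}\label{thm:BV}
For every $n\ge1$, the pair $(\{V_t\},\{E_t\})$ of Theorem \ref{thm:brakke} is a generalized BV flow.
\end{theorem}

\begin{proof}
Only \eqref{intro:BV} remains to be shown. Fix $T>0$ and set
\[
 \Omega:=\R^{n+1}\times(0,T)\,,\qquad \cE:=\{(x,t)\in\Omega:x\in E_t\}\,,\qquad \mu:=\|V_t\|\,dt\,,\qquad W:=(\bH,1)\,,
\]
where the representatives of $E_t$ are chosen so that $\cE$ is measurable. We check the hypotheses of Lemma \ref{lem:tangent}, following the outline of \cite[Section 4]{ST}.

For $\phi\in C^1_c(\Omega)$, apply \eqref{eq:Brakke} on $[0,T]$ to $\|\phi\|_\infty\pm\phi$, cut off far from the support of the flow. This gives \eqref{eq:divmeasure} for the space-time gradient, with $C_0=M$.

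By Fubini's theorem $D_x\chi_\cE=D\chi_{E_t}\,dt$, so $|D_x\chi_\cE|\le\mu$ by Theorem \ref{thm:brakke}(ii). To treat the time derivative, let $\psi\in C^\infty_c(\Omega)$ with $|\psi|\le1$, and let $R>0$. For small $h$, summation by parts and \eqref{eq:swept} with $r=Rh$ give
\begin{align*}
 \Bigl|\int_0^T\int_{E^h_t}\partial_t\psi\,dx\,dt\Bigr|
 &\le\sum_{2\le k\le T/h}\int_{E^h_k\triangle E^h_{k-1}}|\psi_{kh}|\,dx\\
 &\le2R\sum_{2\le k\le T/h}h\,P_{|\psi_{kh}|}(E^h_{k-1})+\frac MR+O(\sqrt h)\,.
\end{align*}
Letting $h\to0$, we get $|\int_\cE\partial_t\psi\,dx\,dt|\le2R\int|\psi|\,d\mu+M/R$. Hence $D_t\chi_\cE$ is a finite measure on $\Omega$, and
\[
 |D_t\chi_\cE|(U)\le2R\,\mu(U)+\frac MR\qquad\text{for all open }U\subset\Omega\text{ and all }R>0\,.
\]
By the outer regularity of $\mu$, a $\mu$-null set has $|D_t\chi_\cE|$-measure at most $M/R$ for every $R$. So $\cE$ has finite perimeter in $\Omega$ and $|D\chi_\cE|\ll\mu$.

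Lemma \ref{lem:tangent} now gives
\[
 D_t\chi_\cE=-\bH\cdot D_x\chi_\cE=\bH\cdot\nu_{E_t}\,|D\chi_{E_t}|\,dt\qquad\text{in }\Omega\,.
\]
Thus, for $\phi\in C^1_c(\R^{n+1}\times[0,\infty))$, the distributional derivative of $t\mapsto\int_{E_t}\phi_t\,dx$ on $(0,T)$ is the integrable function
\[
 t\longmapsto\int_{E_t}\partial_t\phi\,dx+\int_{\partial^*E_t}\phi\,\bH\cdot\nu_{E_t}\,d\HH^n\,.
\]
By \eqref{eq:holder}, $t\mapsto\int_{E_t}\phi_t\,dx$ is continuous on $[0,T]$. So \eqref{intro:BV} holds for all $0\le s<t\le T$, and $T$ was arbitrary.
\end{proof}

\begin{remark}
Corollaries 4.6 and 4.7 of \cite{DS} are deduced there from the conclusions of Theorems \ref{thm:brakke} and \ref{thm:BV}, with no further use of the assumption $n\le6$. They therefore hold in every dimension. The first says that if $|D\chi_{E_0}|$ has Colding--Minicozzi entropy less than $2$, then $V_t=V_{E_t}$ for a.e.\ $t$ and \eqref{intro:energy} holds. The second implies that, if $|E_0|>0$, the flow does not vanish before time $2|E_0|^2/P(E_0)^2$.
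\end{remark}

\end{document}
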